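# The Minimax Regret of Every Policy Class in Adversarial Contextual Bandits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study contextual bandits in which a learner competes with a given class of policies and observes only the rewards of its own actions. The standard guarantees multiply the number of actions by a full-feedback measure of the size of the class. They are optimal for the worst class of a given size, but can be polynomially loose for a particular class.

We determine the minimax regret against adaptive environments for every class of deterministic policies and every horizon $T$, up to a factor $O(\log^{5/2}T)$. The answer is given by a new form of shattering, in which a decision of a random policy is a fair coin for one observer and an unlikely event for another. We also show that evaluating all policies simultaneously is never harder than competing with the best one, up to the same factor. Finally, no single number $D$ attached to the class gives a rate $\min\{T,\sqrt{DT}\}$ at all horizons.

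## 1. Introduction

In a contextual bandit problem, a learner repeatedly sees a context, takes an action and receives the reward of that action alone. A news site, for example, learns whether a reader clicked on the article it displayed, and learns nothing about the other articles. The learner is compared with a class $\Pi$ of *policies*, which map contexts to actions.

Dudík, Erhan, Langford and Li (2014) study two tasks in this setting: estimating the reward of a policy, and finding a good policy. Their analysis shows how the accuracy of an estimate depends on the probabilities with which actions were explored. For a whole class of policies, a second cost enters, namely the size of the class. The usual bounds multiply the two costs. With $K$ actions this gives regret of order $\sqrt{KT\log|\Pi|}$ (Auer et al., 2002; Beygelzimer et al., 2011).

The product is not always the right answer. The policies may disagree in a complicated way about a few popular actions and in a simple way about the rest. This raises a basic question: *which property of a policy class determines its difficulty under bandit feedback?* For online binary classification with full feedback, the answer is the Littlestone dimension.

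We answer the question for adversarial contextual bandits. A random policy is revealed over $m$ steps to two observers, an insider and an outsider. At some steps the insider asks whether the policy takes a certain action. The answer must be a fair coin for the insider, while the outsider must give that action probability at most $1/M$. Let $d(m,M)$ be the largest possible expected number of questions. We prove that the minimax regret is

$$
\max_{mM\le T}\ d(m,M)\sqrt{MT/m}
$$

up to logarithmic factors in $T$. No factor depending on the class or on the number of actions is lost.

In Section 2, we review earlier work. In Section 3, we define the dimension and state the theorems, which are proved in Section 4. In Section 5, we apply them to several classes. Proofs of the technical lemmas are in the appendices.

## 2. Prior Work

### 2.1 Dimensions and Minimax Regret

With full feedback, sequential Rademacher complexity controls minimax regret (Rakhlin, Sridharan and Tewari, 2015). For binary classification, the Littlestone dimension determines it up to constants (Ben-David, Pál and Shalev-Shwartz, 2009; Alon et al., 2021).

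With bandit feedback, Chase, Ito and Mehalel (2025), building on Ito (2024), obtain the tight rate $\sqrt{KT\log(N/K)}$ for the worst collection of $N$ experts. Eldowa et al. (2024) give upper bounds that depend on the similarity of the policies. The decision-estimation coefficient gives general upper and lower bounds for adversarial problems (Foster et al., 2022). These differ by a factor involving $\log|\Pi|$, which is the scale of the gap studied here.

For multiclass classification with bandit feedback, sharp dimensions are known in the *realizable* case. They are the bandit Littlestone dimension for deterministic online learners (Daniely et al., 2015) and the bandit DS dimension for PAC learning (Hanneke et al., 2026). In the agnostic online case, Daniely and Helbertal (2013) and Raman et al. (2024) determine which classes are learnable, and leave polynomial gaps in the rate. They consider classification losses and oblivious environments. We settle the corresponding problem for general rewards and adaptive environments.

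### 2.2 Techniques

Our definition extends the randomized Littlestone dimension of Filmus et al. (2023), which measures the expected depth of a shattered tree. Spending a block of rounds on each node of a tree is due to Ben-David, Pál and Shalev-Shwartz (2009). Hiding one binary problem among many, and charging for exploration, appear in Ito (2024) and Chase, Ito and Mehalel (2025).

The upper bound builds on the information-theoretic analysis of Thompson sampling (Russo and Van Roy, 2016) and on minimax duality (Bubeck et al., 2015; Lattimore and Szepesvári, 2019). Compression and chaining were brought into that analysis by Dong and Van Roy (2018) and Gouverneur et al. (2024). We also use random label requests, as in Cesa-Bianchi, Lugosi and Stoltz (2005), and a stationary-distribution argument in the style of Blum and Mansour (2007).

## 3. The Complexity of a Policy Class

### 3.1 Problem Definition

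Let $\mathcal X$ be a countable set of contexts and $\mathcal A$ a finite set of actions. Let $\Pi\subseteq\mathcal A^{\mathcal X}$ contain at least two policies; it may be infinite. On round $t=1,\dots,T$:

1. The environment, knowing the earlier actions, chooses a context $x_t$ and rewards $r_t\in[0,1]^{\mathcal A}$.
2. The learner sees $x_t$ and chooses an action $a_t$, possibly at random.
3. The learner sees $r_t(a_t)$.

Write $G(\pi)=\sum_t r_t(\pi(x_t))$. The *minimax regret* is

$$
R_T(\Pi)=\inf_{\text{learner}}\ \sup_{\text{environment}}\ \mathbf E\Big[\sup_{\pi\in\Pi}G(\pi)-\sum_t r_t(a_t)\Big].
$$

In *policy evaluation*, the learner explores as it wishes and then reports an estimate $\hat G(\pi)$ for every policy. The minimax error is

$$
\mathrm{Err}_T(\Pi)=\inf_{\text{learner}}\ \sup_{\text{environment}}\ \mathbf E\sup_{\pi\in\Pi}|\hat G(\pi)-G(\pi)|.
$$

Randomized environments are mixtures of deterministic ones, so allowing them changes neither quantity. Throughout, $C$ denotes an absolute constant that may change from line to line.

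### 3.2 Existing Approaches

Let $K=\max_x|\{\pi(x):\pi\in\Pi\}|\ge2$. The Littlestone dimension of a binary class is the largest depth of a complete binary tree of queries in which every branch is consistent with a member of the class. Let $L$ be the Littlestone dimension of the functions $(x,a)\mapsto\mathbf 1[\pi(x)=a]$.

Embedding a multiarmed bandit or a full-feedback problem gives a lower bound of order $\sqrt{(K+L)T}$ for $T\ge K+L$. Exponential weighting over a cover of the class gives an upper bound of order $\sqrt{KLT}$, up to logarithms. Section 5.2 shows that both rates occur, so $K$ and $L$ do not determine the regret.

### 3.3 Hidden Shattering

**Definition 3.1.** A *shattering process* of length $m$ is a finite probability space carrying:

- a public filtration $\mathcal P_1\subseteq\dots\subseteq\mathcal P_m$ and a private filtration $\mathcal F_1\subseteq\dots\subseteq\mathcal F_{m+1}$, with $\mathcal P_i\subseteq\mathcal F_i$;
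- an $\mathcal F_{m+1}$-measurable random policy $\pi\in\Pi$;
- for each $i\le m$, a $\mathcal P_i$-measurable context $x_i$ and an $\mathcal F_i$-measurable *query* $\alpha_i\in\mathcal A\cup\{\bot\}$, where $\bot$ means no query.

The *answer* $y_i=\mathbf 1[\pi(x_i)=\alpha_i]$ must be $\mathcal F_{i+1}$-measurable and fair:

$$
\mathbf P[y_i=1\mid\mathcal F_i]=1/2\quad\text{whenever }\alpha_i\ne\bot .
$$

Let $\nu_i(a)=\mathbf P[\pi(x_i)=a\mid\mathcal P_i]$. The process is *$M$-hidden* if $\nu_i(\alpha_i)\le1/M$ whenever $\alpha_i\neq\bot$. The *hidden dimension* $d(m,M)$ is the supremum of the expected number of queries over $M$-hidden processes of length $m$.

A process is a random walk down a finite tree with chance nodes, fair binary nodes and policies at the leaves. The outsider sees only part of the walk. The definition involves neither rewards nor a learner. Put

$$
\Phi_T(\Pi)=\max_{m,M\in\{1,2,\dots\},\ mM\le T}\ d(m,M)\sqrt{MT/m}.
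$$

Clearly $d(m,M)\le m$. Also, $d$ is nondecreasing in $m$ and nonincreasing in $M$. The following facts are proved in Appendix A.

**Lemma 3.2.** *In an $M$-hidden process, let $q_{i,a}=\mathbf P[\alpha_i=a\mid\mathcal P_i]$.*

*(i) We have $q_{i,a}\le2/M$, and hence $d(m,M)\le2Km/M$.*

*(ii) Suppose the functions $\mathbf 1[\pi(x)=a]$ have Littlestone dimension $v$ on a set $S\subseteq\mathcal X\times\mathcal A$. Then the expected number of queries with $(x_i,\alpha_i)\in S$ is at most $2v$.*

*(iii) We have $d(1,K)=1$, and hence $\Phi_T\ge\min\{T,\sqrt{KT}\}$.*

### 3.4 Main Results

**Theorem 3.3.** *For every class $\Pi$ and every $T\ge2$,*

$$
\frac{\Phi_T(\Pi)}{100}\ \le\ R_T(\Pi)\ \le\ C\,\Phi_T(\Pi)\log^{5/2}T .
$$

The formula has a simple reading. Divide time into $m$ blocks of length $n=T/m$. A learner with small regret can afford to play an action of public probability $1/M$ about $n/M$ times per block. It then knows the total reward of that action only to within $\sqrt{Mn}$. Each hidden query lets the environment turn this uncertainty into regret.

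**Theorem 3.4.** *For every class $\Pi$ and every $T\ge2$, we have $\mathrm{Err}_T(\Pi)\le C\,\Phi_T(\Pi)\log^{5/2}T$. In particular,*

$$
\mathrm{Err}_T(\Pi)\le C\,R_T(\Pi)\log^{5/2}T .
$$

## 4. Analysis

### 4.1 Lower Bound

Fix an $M$-hidden process of length $m$ with $mM\le T$. Let $n=\lfloor T/m\rfloor\ge M$. The environment simulates the process, showing $x_i$ throughout the $i$th block of $n$ rounds. Any remaining rounds have zero rewards.

Suppose first that $M\ge3$, and set

$$
\Delta=\frac18\sqrt{\frac Mn}\le\frac18,\qquad p_{i,a}=\frac12-\frac{\Delta Mq_{i,a}}8\in\Big[\frac{15}{32},\frac12\Big].
$$

At the start of block $i$, the environment has drawn an atom of $\mathcal F_i$. It draws a fresh uniform sign $\xi$ and sets $z_1=0$. On round $t=1,\dots,n$ of the block:

1. It draws independent Bernoulli rewards with means
$$p_{i,a}+\mathbf 1[a=\alpha_i]\,\Delta(\xi-z_t).$$
2. If the learner plays $\alpha_i$, then, with $p=p_{i,\alpha_i}$, it sets
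$$z_{t+1}=z_t+\Delta(1-z_t^2)\frac{r_t(\alpha_i)-p}{p(1-p)}.\tag{4.1}$$
Otherwise $z_{t+1}=z_t$.

After the block, if $\alpha_i\ne\bot$, it sets $y_i=1$ with probability $\frac12+\frac14(\xi-z_{n+1})$. In all other cases $y_i=0$. It then draws an atom of $\mathcal F_{i+1}$ from the law of the process given $\mathcal F_i$ and $y_i$.

Equation (4.1) makes $z_t$ the posterior mean of $\xi$. Subtracting it prevents the observed rewards from revealing anything private. The answer $y_i$ nevertheless remains correlated with the rewards that the learner did not see. Let $N_{i,a}$ be the number of times the learner plays $a$ in block $i$. The next lemma is proved in Appendix B.

**Lemma 4.1.** *For every learner, the simulated process has its original law. In block $i$, the learner's expected reward is $\mathbf E\sum_ap_{i,a}N_{i,a}$, and the expected reward of $\pi$ is at least*

$$
\mathbf E\sum_a\Big[n\nu_i(a)p_{i,a}+\frac\Delta4q_{i,a}\big(n-(1+5n\Delta^2)N_{i,a}\big)\Big].
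$$

**Proof of the lower bound in Theorem 3.3.** For $M\ge3$, subtract the two expressions in Lemma 4.1. The expected regret to $\pi$ in block $i$ is at least

$$
\Delta\,\mathbf E\sum_aq_{i,a}\Big[\frac n4-\frac{nM\nu_i(a)}8+\Big(\frac M8-\frac14-\frac{5M}{256}\Big)N_{i,a}\Big].
$$

The coefficient of $N_{i,a}$ is positive, and $M\nu_i(a)\le1$ whenever $q_{i,a}>0$. The display is therefore at least

$$
\frac{n\Delta}{8}\,\mathbf P[\alpha_i\ne\bot]=\frac{\sqrt{Mn}}{64}\,\mathbf P[\alpha_i\ne\bot].
$$

For $M\le2$, use a simpler environment. Give $\alpha_i$ independent fair $0/1$ rewards, and give every other action reward $1/2$. Let $y_i$ be the majority of these $n$ bits, with ties broken at random. The process again has its original law, and the learner earns $n/2$ per block in expectation.

Per query, $\pi$ earns an additional $\mathbf E|S_n|/4$, where $S_n$ is a sum of $n$ independent uniform signs. Hölder's inequality and $\mathbf ES_n^4\le3n^2$ give $\mathbf E|S_n|\ge\sqrt{n/3}$. The gain per query thus again exceeds $\sqrt{Mn}/64$.

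Sum over blocks, use $n\ge T/(2m)$ and $64\sqrt2<100$, and take the supremum over processes, $m$ and $M$. ∎

### 4.2 Upper Bound

#### 4.2.1 Reduction to a known prior

If $K\ge T$, both upper bounds are trivial by Lemma 3.2(iii). Assume $K<T$, so that $\Phi:=\Phi_T\ge\sqrt{KT}$. At each context, restrict the learner to $K$ actions that include all those used by $\Pi$. After relabeling, $|\mathcal A|=K$.

Rounding rewards down to multiples of $1/T$ changes regret and evaluation error by at most $1$, so we assume rewards lie on this grid. We may also assume that $\mathcal X$ is finite. Indeed, a learner is specified by an action distribution at each history and estimates in $[0,T]^\Pi$ at each final history. Randomized estimates can be replaced by their means. These specifications form a compact product space. Each deterministic environment uses finitely many contexts, and a guarantee against it is a closed condition. A bound for all finite context sets therefore extends by the finite intersection property.

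There are now finitely many policies and finitely many deterministic environments. By the minimax theorem, it suffices to find a learner for an environment $\sigma$ drawn from a known prior.

Let $H_t$ be the learner's view just before it chooses $a_t$, including $x_t$. Let $H_{T+1}$ be its final view. The law of $\sigma$ given a view is the prior restricted to the environments consistent with that view. In particular, it does not depend on the learner's strategy.

A *target* is a pair $(\pi^*,s)\in\Pi\times\{-1,0,1\}$, drawn from a fixed conditional distribution given $(\sigma,a_1,\dots,a_T)$. Write $b_t(a)=\mathbf 1[\pi^*(x_t)=a]$.

**Lemma 4.2.** *For every target, there is a learner whose action distributions $\mu_t$ satisfy $\mu_t=\mathbf E[b_t\mid H_t]$.*

*Proof.* Proceed backward in time. Once the strategy after round $t$ is fixed, each view $H_t$ determines the stochastic matrix

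$$Q(a',a)=\mathbf P[\pi^*(x_t)=a\mid H_t,a_t=a'].$$

Take $\mu_t$ to be a stationary distribution of $Q$. Choices at earlier rounds do not change this matrix. ∎

Fix this learner. We analyze it through the inverse propensity estimates

$$\hat r_t(a)=\frac{r_t(a)\mathbf 1[a_t=a]}{\mu_t(a)},$$

taken to be zero when $a\ne a_t$.

#### 4.2.2 Short descriptions of the target

A *level* is a power of two $M$ with $1\le M\le\sqrt{KT}$. Let

$$A_t^M=\{a:1/(2M)<\mu_t(a)\le1/M\}.$$

For a level $M$ and an integer $1\le m\le T/M$, we construct messages $w_1,\dots,w_T$ that describe the target on these actions. They are used only in the analysis.

Draw bits $J=(J_1,\dots,J_T)$ with mean $m/T$, independently of each other and of everything else. Recursively, let

$$f_t=\mathbf E[b_t\mid H_t,J_{<t},w_{<t}].$$

Put $Y=\pi^*(x_t)$, and draw $Y'$ from $f_t$ using fresh randomness. If $J_t=1$ and $Y\ne Y'$, pick one of $Y,Y'$ uniformly, and call it $\alpha_t$ if it belongs to $A_t^M$. In every other case, put $\alpha_t=\bot$. The message is $w_t=(\alpha_t,\mathbf 1[Y=\alpha_t])$.

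These messages are themselves hidden fair queries, so the dimension limits their number. This gives the next lemma, proved in Appendix C. Here $\mathrm{Ent}$ is Shannon entropy in nats.

**Lemma 4.3.** *The messages satisfy*

$$
\mathbf E\sum_t\sum_{a\in A_t^M}f_t(a)(1-f_t(a))\le\frac{2T}m\,d(m,M),\tag{4.2}
$$

$$
\mathrm{Ent}(w_1,\dots,w_T)\le2d(m,M)\log(2KT)+1.\tag{4.3}
$$

*With $\mu_t$ in place of $f_t$, the left side of (4.2) is at most $T\,d(1,M)$.*

The next lemma, also proved in Appendix C, bounds the contribution of any correction that has a short description.

**Lemma 4.4.** *Let $J$ be independent of the environment, the play and the target. Let $W$ be a finite-valued random variable that determines $s$. Let $h_t$ be a function of $(H_t,J,W)$, supported on $A_t^M$, such that*

$$\mathbf E[h_t\mid H_t,J]=0\quad\text{and}\quad|\langle h_t,r\rangle|\le1\ \text{ for all }r\in[0,1]^{\mathcal A}.$$

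*Put $V=\mathbf E\sum_t\|h_t\|_2^2$ and $\Lambda=\mathrm{Ent}(W)$. Then each of*

$$
\mathbf E\sum_t\langle h_t,\hat r_t\rangle\qquad\text{and}\qquad\mathbf E\Big[s\sum_t\langle h_t,r_t-\hat r_t\rangle\Big]
$$

*is at most $3\sqrt{MV\Lambda}+6M\Lambda$.*

#### 4.2.3 Chaining

**Lemma 4.5.** *There is a decomposition $b_t=\mu_t+g_t+e_t$, where $g_t$ is a function of $\pi^*$, $H_t$ and independent auxiliary randomness, such that*

$$
\mathbf E\sum_t\|e_t\|_1,\qquad\mathbf E\sum_t\langle g_t,\hat r_t\rangle,\qquad\mathbf E\Big[s\sum_t\langle g_t,r_t-\hat r_t\rangle\Big]
$$

*are all at most $C\Phi\log^{5/2}T$.*

*Proof.* Construct messages for every level $M$ and every power of two $1\le m\le T/M$, with independent auxiliary randomness. Let $J$ collect all the activation bits. Denote the predictions by $f_t^{M,m}$, and set $f_t^{M,1/2}=\mu_t$. Let $h_t^{M,m}$ equal $f_t^{M,m}-f_t^{M,m/2}$ on $A_t^M$ and zero elsewhere. Define

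$$g_t=\sum_{M,m}h_t^{M,m},\qquad e_t=b_t-\mu_t-g_t.$$

*The remainder.* Actions in no level have $\mu_t(a)\le1/\sqrt{KT}$. Since $\mathbf E[\,|b_t(a)-\mu_t(a)|\mid H_t]\le2\mu_t(a)$, they contribute at most $2\sqrt{KT}\le2\Phi$ to $\mathbf E\sum_t\|e_t\|_1$.

On $A_t^M$ we have $e_t=b_t-f_t^{M,m}$ for the largest $m$, which satisfies $T/m<2M$. A Bernoulli variable with mean $f$ has mean absolute deviation $2f(1-f)$. By (4.2), this level contributes at most

$$\frac{4T}{m}\,d(m,M)\le4\sqrt2\,\Phi.$$

There are at most $C\log T$ levels, which proves the first bound.

*The corrections.* Fix $(M,m)$ and write $d=d(m,M)$. Apply Lemma 4.4 to $h_t^{M,m}$, where $W$ consists of $s$ and the messages at scales $m$ and $m/2$. There are no messages at scale $1/2$. The hypotheses hold because both predictions are probability vectors with conditional mean $\mu_t$ given $(H_t,J)$.

We have $(f-f')^2\le2(b-f)^2+2(b-f')^2$, and $\mathbf E(b-f)^2=\mathbf Ef(1-f)$ for each prediction. Lemma 4.3 and monotonicity of $d$ give

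$$V\le12dT/m,\qquad\Lambda\le4d\log(2KT)+4.$$

Now $d^2MT/m\le\Phi^2$ by definition, and $dMT/m\le2KT\le2\Phi^2$ by Lemma 3.2. Hence

$$\sqrt{MV\Lambda}\le C\Phi\sqrt{\log T}.$$

Also $Md\le\Phi\sqrt{Mm/T}$ and $M\le\Phi$, so

$$M\Lambda\le C\Phi\sqrt{Mm/T}\,\log T+4\Phi.$$

For each level, the terms $\sqrt{Mm/T}$ form a geometric series with bounded sum. There are at most $C\log^2T$ pairs $(M,m)$. Summing proves the other two bounds. ∎

**Proof of the upper bound in Theorem 3.3.** Let $\pi^*$ maximize $G$, and let $s=1$. The expected regret of the learner in Lemma 4.2 is

$$
\mathbf E\sum_t\langle b_t-\mu_t,r_t\rangle=\mathbf E\sum_t\big[\langle g_t,\hat r_t\rangle+\langle g_t,r_t-\hat r_t\rangle+\langle e_t,r_t\rangle\big].
$$

Lemma 4.5 bounds all three terms. ∎

### 4.3 Policy Evaluation

**Proof of Theorem 3.4.** Given the final view, draw $\sigma'$ from the posterior independently of $\sigma$. Let $G'(\pi)$ be the reward of $\pi$ under $\sigma'$ with the same actions of the learner. Let $\pi^*$ maximize $|G-G'|$, with ties broken by a fixed order, and let $s$ be the sign of $G(\pi^*)-G'(\pi^*)$. This defines a target, because the posterior does not depend on the learner's strategy.

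Use the learner of Lemma 4.2, and report $\hat G=\mathbf E[G\mid H_{T+1}]$. Exchanging $\sigma$ and $\sigma'$ preserves the joint law, the view and $\pi^*$, and it reverses $s$. By Jensen's inequality and this symmetry,

$$
\mathbf E\max_\pi|\hat G(\pi)-G(\pi)|\le\mathbf E\big[s\,(G(\pi^*)-G'(\pi^*))\big]=2\,\mathbf E[s\,G(\pi^*)].
$$

Decompose

$$
G(\pi^*)=\sum_t\big[\langle\mu_t+g_t,\hat r_t\rangle+\langle\mu_t,r_t-\hat r_t\rangle+\langle g_t,r_t-\hat r_t\rangle+\langle e_t,r_t\rangle\big].
$$

The first term depends only on the view, $\pi^*$ and independent randomness. By the symmetry, its product with $s$ has mean zero.

The second term is $\langle\mu_t,r_t\rangle-r_t(a_t)$, a martingale difference bounded by $1$. Its sum has expected absolute value at most $\sqrt T\le\Phi$. Lemma 4.5 bounds the contributions of the last two terms. ∎

## 5. Examples

### 5.1 Actions of Unequal Complexity

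Number the actions $1,2,\dots$ in any order. Let $L_k$ be the Littlestone dimension of the functions $\mathbf 1[\pi(x)=a]$ on the pairs with $a\ge k$.

**Corollary 5.1.** $R_T(\Pi)\le C\sqrt{T\max_kkL_k}\,\log^{5/2}T$.

*Proof.* Take an $M$-hidden process of length $m$ with $d>0$ expected queries, and put $k=\lceil dM/(4m)\rceil$. By Lemma 3.2(i), the actions below $k$ receive at most $2(k-1)m/M\le d/2$ expected queries. Part (ii) then gives $L_k\ge d/4$. Therefore $d^2M/m\le16kL_k$. ∎

For instance, if there are $K$ actions and $L_k\le1+L/k$, the regret is at most $\sqrt{(K+L)T}$ up to logarithms.

### 5.2 Classes with the Same Classical Dimensions

Let $\mathcal C$ be a class of $\{0,1\}$-valued functions with Littlestone dimension $v\ge1$. Consider the policies $x\mapsto j\,c(x)$, with $j\in\{1,\dots,u\}$ and $c\in\mathcal C$.

Choose $j$ uniformly and privately, and walk down a shattered tree of $\mathcal C$, always querying action $j$. The contexts are independent of $j$, so this process is $u$-hidden. Thus $d(v,u)=v$, and

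$$R_T\ge\sqrt{uvT}/100\qquad\text{for }T\ge uv.\tag{5.1}$$

When $\mathcal C=\{0,1\}^v$, this recovers the worst-case order $\sqrt{KT\log(N/K)}$ for expected regret. Chase, Ito and Mehalel (2025) prove that order for pseudo-regret as well.

Now take $k$ contexts and actions $0,\dots,k$. Let $\Pi_1$ be the class above with $u=k$ and $\mathcal C=\{0,1\}^k$. Let $\Pi_2$ consist of $\{0,1\}^k$ and the constant policies $2,\dots,k$. Both classes have $K=k+1$ and $k\le L\le\log_2|\Pi|\le2k$.

Their bandit Littlestone dimensions, which are the optimal deterministic mistake bounds in the realizable case, also lie between $k$ and $2k$. The lower bound holds because both contain the cube. For $\Pi_1$, predict $0$ until a context is known to be nonzero, and there try the remaining values of $j$. For $\Pi_2$, eliminate the constants and then learn the cube.

Yet for $T\ge k^2$,

$$R_T(\Pi_1)\ge\frac{k\sqrt T}{100},\qquad R_T(\Pi_2)\le C\sqrt{kT}\log^{5/2}T.$$

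The first bound is (5.1). The second follows from Corollary 5.1, since the actions other than $0$ and $1$ together have Littlestone dimension at most $1$ in $\Pi_2$.

### 5.3 No Single Number Suffices

**Theorem 5.2.** *For every prime $q$, there is a finite class with*

$$R_{q^4}\ge q^3/100\qquad\text{and}\qquad R_{q^2}\le Cq^{5/3}\log^{5/2}q.$$

*Consequently, no function $D(\Pi)$ makes $R_T(\Pi)$ equal to $\min\{T,\sqrt{D(\Pi)T}\}$, up to a fixed polylogarithmic factor in $T$, for all classes and horizons.*

*Proof.* The contexts are the points of $\mathbb F_q^2$. The actions are $0$ and the $q+1$ directions of lines. A policy chooses a line and a subset of it. It plays the direction of the line on that subset and $0$ elsewhere. Thus $K=q+2$ and $L\le\log_2|\Pi|\le Cq$.

For the lower bound, choose a line uniformly and privately. Present all $q^2$ points in a fixed order. At each point of the line, query its direction and decide membership in the subset by a fair coin. With the trivial public filtration, each direction has probability $1/(2q^2+2q)$. Hence $d(q^2,q^2)\ge q$, and the first bound follows.

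For the upper bound, take an $M$-hidden process of length $m$ with $d$ expected queries. Action $0$ receives at most $2m/M$ of them. By fairness, the expected number of direction queries up to and including the first positive answer is at most $2$.

That answer identifies the line for the insider. Each later direction query uses the direction of this line, at one of its points not yet queried in that direction. Fix an integer $k\ge1$. Except for at most $k-1$ of these later queries, the line contains $k$ distinct earlier contexts other than the current one.

At most $m/k$ lines through the current context have this property, and this set of lines is public. Lemma 3.2(i), with $k=\lceil m/\sqrt M\rceil$, gives

$$d\le\frac{2m}M+2+(k-1)+\frac{2m^2}{kM}\le2+\frac{5m}{\sqrt M}.$$

If $d\le4$, then $d^2M/m\le8K$ by Lemma 3.2(i). Otherwise the last display gives $d^2M/m\le100m$. Moreover $d\le2L$, so $d^2M/m\le Cq^2T/m^2$ whenever $mM\le T$. Combining these bounds,

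$$\Phi_T^2/T\le C\big(q+(q^2T)^{1/3}\big).$$

Theorem 3.3 at $T=q^2$ gives the second bound.

Up to logarithms, the first bound forces $D\ge q^2$. For large $q$, the second forces $D\le q^{4/3}$. ∎

## 6. Conclusions

Hidden shattering determines the minimax regret of every deterministic policy class in adversarial contextual bandits, up to logarithmic factors in the horizon. Bandit feedback is costly to the extent that a class can keep making unpredictable decisions on actions that look unlikely in advance.

The upper bounds hold in particular for stochastic and oblivious environments. The lower bound uses adaptivity and general reward vectors, and we do not claim that it holds for those environments, for pseudo-regret or for classification losses. Our learner is obtained by minimax duality, with no guarantee of computational efficiency. Classes of randomized policies are not covered.

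## Appendix A: Proof of Lemma 3.2

(i) Fairness gives

$$q_{i,a}=2\,\mathbf P[\alpha_i=a,\ \pi(x_i)=a\mid\mathcal P_i]\le2\nu_i(a).$$

If $q_{i,a}>0$, then $\nu_i(a)\le1/M$. At most $K$ actions have $\nu_i(a)>0$, so each step has a query with probability at most $2K/M$.

(ii) Track the policies consistent with the answers so far. At a query in $S$, both answers leave a nonempty class. At least one answer lowers its Littlestone dimension on $S$, since otherwise two deepest trees could be joined into a deeper one. Each such query therefore lowers the dimension by at least $1/2$ in expectation. The total decrease is at most $v$.

(iii) Take a context $x$ with $K$ available actions, and choose $\pi$ so that $\pi(x)$ is uniform among them. Let $\alpha_1=\pi(x)$ with probability $1/2$, and otherwise let $\alpha_1$ be uniform among the other $K-1$ actions. Let $\mathcal P_1$ be trivial and let $\alpha_1$ generate $\mathcal F_1$. The query is fair and $K$-hidden. For the bound on $\Phi_T$, take $m=1$ and $M=\min\{K,T\}$. ∎

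## Appendix B: Proof of Lemma 4.1

*The joint law.* Suppose $z_t$ is the mean of $\xi$ given $\mathcal F_i$ and the learner's view so far. Given this information and $a_t$, the observed reward is Bernoulli with mean $p_{i,a_t}$. If $a_t=\alpha_i$, Bayes' rule gives the new mean of $\xi$ as

$$z_t+\frac{\Delta(1-z_t^2)}{p}\ \text{ after a reward of }1,\qquad z_t-\frac{\Delta(1-z_t^2)}{1-p}\ \text{ after a reward of }0.$$

This is (4.1). Other actions reveal nothing about $\xi$. By induction, $z_t$ is always the posterior mean. In particular $|z_t|\le1$, so all probabilities in the construction are valid.

Let $F_i$ and $P_i$ be the atoms of $\mathcal F_i$ and $\mathcal P_i$, and let $O_i$ list the actions and observed rewards of block $i$. We have shown that the law of $O_i$ given $(F_i,O_{<i})$ depends on $F_i$ only through $P_i$. Call it $Q_i(\cdot\mid P_i,O_{<i})$.

The variable $\zeta=\xi-z_{n+1}$ has mean zero given $(F_i,O_{\le i})$. Hence the answer to a query remains fair given this information, and $F_{i+1}$ has its original conditional law. The joint law therefore factors as

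$$\mathbf P(F_{m+1})\prod_iQ_i(O_i\mid P_i,O_{<i}).$$

So the process has its original law, and $N_{i,a}$ is conditionally independent of $\alpha_i$ given $\mathcal P_i$. The formula for the learner's reward also follows.

*The reward of $\pi$.* Put $u_t(a)=r_t(a)-p_{i,a}$, which has mean zero given $\mathcal F_i$. The terms $p_{i,a}$ contribute $n\,\mathbf E\sum_a\nu_i(a)p_{i,a}$.

Given $\mathcal F_i$ and all the randomness of the block before $y_i$ is drawn, the probability that $\pi(x_i)=a$ is an affine function of $\zeta$ with $\mathcal F_i$-measurable coefficients. Its slope is $1/4$ when $a=\alpha_i$. It remains to compute $\mathbf E[\zeta u_t(a)\mid\mathcal F_i]$.

The event $a_t=a$ contributes zero, because $u_t(a)$ is then observed and $\zeta$ has mean zero given the observations. On the event $a_t\ne a$, the coin used to draw $r_t(a)$ affects nothing else, so $u_t(a)$ may be replaced by $\mathbf 1[a=\alpha_i]\Delta(\xi-z_t)$. Finally,

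$$\mathbf E[\zeta(\xi-z_t)\mid F_i,O_{\le i}]=1-z_{n+1}^2.$$

The additional expected reward of $\pi$ is thus exactly

$$
\frac\Delta4\,\mathbf E\big[\mathbf 1[\alpha_i\ne\bot]\,(n-N_{i,\alpha_i})(1-z_{n+1}^2)\big].
$$

Each play of $\alpha_i$ gives the martingale $z_t$ an increment of conditional variance at most $\Delta^2/(p(1-p))\le5\Delta^2$. Hence, on $\alpha_i\ne\bot$,

$$\mathbf E[z_{n+1}^2\mid\mathcal F_i]\le5\Delta^2\,\mathbf E[N_{i,\alpha_i}\mid\mathcal F_i].$$

The lemma follows from $(n-N)(1-z^2)\ge n-N-nz^2$ and the identity $\mathbf E[\mathbf 1[\alpha_i=a]N_{i,a}]=\mathbf E[q_{i,a}N_{i,a}]$. ∎

## Appendix C: Proofs of Lemmas 4.3 and 4.4

**Proof of Lemma 4.3.** The bits $J_{\ge t}$ are independent of $(\pi^*,H_t,J_{<t},w_{<t})$. Hence $f_t=\mathbf E[b_t\mid H_t,J,w_{<t}]$. Given $(H_t,J,w_{<t})$, every $a\in A_t^M$ satisfies

$$
\mathbf P[\alpha_t=a,\,Y=a]=\mathbf P[\alpha_t=a,\,Y\ne a]=\tfrac12J_tf_t(a)(1-f_t(a)).\tag{C.1}
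$$

Condition on $J$, and split the rounds with $J_t=1$ into consecutive groups of size $m$, the last possibly shorter. In each group, let $H_t$ generate the public information and $(H_t,w_{<t},\alpha_t)$ the private information. Let the final private $\sigma$-field contain everything.

These are filtrations, and each answer is part of the next private $\sigma$-field. The queries are fair by (C.1). They are $M$-hidden because, on $A_t^M$,

$$\mathbf P[\pi^*(x_t)=a\mid H_t,J]=\mu_t(a)\le1/M.$$

Each group therefore has at most $d(m,M)$ expected queries. The expected number of groups is at most $\mathbf E\sum_tJ_t/m+1=2$. With $\rho_t=\mathbf P[\alpha_t\ne\bot]$, we obtain

$$\sum_t\rho_t\le2d(m,M).$$

On the other hand, $J_t$ is independent of $(f_t,A_t^M)$, so (C.1) gives

$$\rho_t=\frac mT\,\mathbf E\sum_{a\in A_t^M}f_t(a)(1-f_t(a)).$$

This proves (4.2). Making the same query on a single round, with no earlier messages, gives an $M$-hidden process of length one. This proves the claim about $\mu_t$.

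A message with $\alpha_t\ne\bot$ takes at most $2K$ values. Thus

$$\mathrm{Ent}(w_t)\le\rho_t\log(2eK/\rho_t)\le\rho_t\log(2KT)+1/T,$$

where the last step bounds the concave function $\rho\log(e/\rho)$ by its tangent at $1/T$. Subadditivity of entropy gives (4.3). ∎

**Proof of Lemma 4.4.** The Donsker–Varadhan inequality states that $\mathbf E_P\psi\le\mathrm{KL}(P\|Q)+\log\mathbf E_Qe^\psi$. Let $Z'$ be a copy of a random variable $Z$, independent of $W$. Suppose $|\varphi|\le3M$ and $\mathbf E\varphi(W,Z')=0$. Since $e^u\le1+u+u^2$ for $|u|\le1$, we get

$$
\mathbf E\varphi(W,Z)\le\frac{I(W;Z)}\eta+\eta\,\mathbf E\varphi(W,Z')^2\qquad\text{for }0<\eta\le\frac1{3M},\tag{C.2}
$$

where $I$ denotes mutual information.

For the first sum, apply (C.2) conditionally on $(H_t,J)$, with

$$Z=(a_t,r_t(a_t)),\qquad\varphi=h_t(a_t)r_t(a_t)/\mu_t(a_t).$$

Here $|\varphi|\le2M$. Under the product law, $\varphi$ has mean zero because $\mathbf E[h_t\mid H_t,J]=0$. Its second moment is at most the conditional expectation of

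$$\sum_{a\in A_t^M}h_t(a)^2/\mu_t(a)\le2M\|h_t\|_2^2.$$

Since $H_{t+1}$ determines $(H_t,Z)$, the chain rule bounds the sum of the conditional mutual informations by $\Lambda$.

For the second sum, condition on $(\sigma,a_1,\dots,a_{t-1},J)$, which determines $H_t$ and $r_t$. Take

$$Z=a_t,\qquad\varphi=s\big(\langle h_t,r_t\rangle-h_t(a_t)r_t(a_t)/\mu_t(a_t)\big).$$

Here $|\varphi|\le1+2M\le3M$. Under the product law, the action has law $\mu_t$ for each value of $W$. So $\varphi$ has mean zero and the same second-moment bound. The conditional mutual informations again sum to at most $\Lambda$.

Each of the two sums is therefore at most $\Lambda/\eta+2\eta MV$. Minimizing over $0<\eta\le1/(3M)$ gives at most $3\sqrt{MV\Lambda}+6M\Lambda$. ∎
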